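\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\CC}{\mathbb C}\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Ga}{\mathbb G_a}
\newcommand{\bG}{\mathbf G}\newcommand{\bP}{\mathbf P}\newcommand{\bM}{\mathbf M}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gk}{\mathfrak k}\newcommand{\gu}{\mathfrak u}
\newcommand{\se}{\mathsf e}\newcommand{\sH}{\mathsf H}
\newcommand{\SO}{\on{SO}}\newcommand{\Sp}{\on{Sp}}\newcommand{\GL}{\on{GL}}
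\newcommand{\PGL}{\on{PGL}}\newcommand{\Aff}{\on{Aff}}\newcommand{\Bes}{\on{Bes}}
\newcommand{\Mir}{\on{Mir}}\newcommand{\Bun}{\on{Bun}}\newcommand{\LS}{\on{LS}}
\newcommand{\Pic}{\on{Pic}}\newcommand{\Aut}{\on{Aut}}\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}\newcommand{\RG}{\on{R\Gamma}}\newcommand{\D}{\on{D}}
\newcommand{\QCoh}{\on{QCoh}}\newcommand{\IndCoh}{\on{IndCoh}}
\newcommand{\Nilp}{{\on{Nilp}}}\newcommand{\Ran}{{\on{Ran}}}
\newcommand{\Rep}{\on{Rep}}\newcommand{\Res}{\on{Res}}\newcommand{\Loc}{\on{Loc}}
\newcommand{\Eis}{\on{Eis}}\newcommand{\CT}{\on{CT}}\newcommand{\coeff}{\on{coeff}}
\newcommand{\id}{\on{id}}\newcommand{\pr}{\on{pr}}\newcommand{\sq}{\on{sq}}
\newcommand{\Gtr}{\Gamma_{\rm tr}}
\newcommand{\Sect}[1]{\bigskip\centerline{\scshape #1}\bigskip}
\newcommand{\Par}[1]{\par\medskip\noindent #1\ }
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}
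\newtheorem{Th}{Theorem}\newtheorem{Pp}{Proposition}
\newtheorem{Lm}{Lemma}\newtheorem{Cor}{Corollary}
\theoremstyle{definition}\newtheorem{Def}{Definition}
\theoremstyle{remark}\newtheorem{Rem}{Remark}

\begin{document}
\title{Geometric theta-lifting for the dual pair $\SO_{2m},\Sp_{2n}$\\ and the Langlands equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be a smooth projective complex curve, $G=\Sp_{2n}$ and $H=\SO_{2m}$. Lysenko showed that the theta-kernel $\Aut_{G,H}$ on $\Bun_G\times\Bun_H$ intertwines the Hecke operators of the two groups. We determine its image under the geometric Langlands equivalence, up to a shift, for all $m,n$ and in every genus.

For $m=n$ and $m=n+1$ we find that theta-lifting corresponds to the direct image between the stacks of local systems, as expected by V.~Lafforgue and Lysenko. In general the theta-kernel corresponds to the $L$-sheaf of the Bessel subgroup of $\SO_{2n+1}\times\SO_{2m}$. This proves the global conjecture of Ben-Zvi, Sakellaridis and Venkatesh for this dual pair, including its non-tempered part.
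\end{abstract}

\Sect{1. Introduction}

\noindent 1.1 In \cite{Ly} Lysenko introduced the theta-kernel $\Aut_{G,H}$ for $G=\Sp_{2n}$, $H=\SO_{2m}$. His main theorem says that the resulting theta-lifting functors commute with Hecke operators, along a homomorphism between the dual groups which in general involves the $\SL_2$ of Arthur. This gives the eigenvalue of the lift of a Hecke eigensheaf. It does not identify the lift, nor does it show that the lift is nonzero.

In characteristic zero the geometric Langlands equivalence is now available \cite{GLC}, so one can ask for the spectral counterpart of the kernel itself. For $m\in\{n,n+1\}$, Lafforgue and Lysenko \cite{LL2} proposed that theta-lifting should be the direct image for the map of stacks of local systems. For general $m,n$, the conjectures of (\cite{BZSV}, Section~12) predict an $L$-sheaf built from the Bessel subgroup and the spectral exponential sheaf. We prove both predictions (Theorems~\ref{Th1}--\ref{Th4}).

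We work with $D$-modules over $\CC$ and do not compute the overall cohomological shift. We make no claim in positive characteristic, which is the setting of \cite{Ly}.

\Par{1.2} The local results of \cite{Ly} have recently been raised to derived equivalences. Mezer \cite{Me} treats $(\SO_{2n},\Sp_{2n})$ and indicates that his method applies to unequal ranks. See Fu \cite{Fu} for $(\GL_n,\GL_m)$, and \cite{BFKT} for $(\SO_{2n+1},\Sp_{2n})$, where the global statement is left as a conjecture. We do not use these results.

On the global side, Feng and Wang \cite{FW} treat the Iwasawa--Tate and Hecke periods. Chen and Wang \cite{CW} obtain part of the conjecture for the Gross--Prasad period, over the irreducible locus; there the roles of the two sides are opposite to ours. Suzuki \cite{Su} computes the image of the constant sheaf for any reductive group. For our groups his theorem is the case $mn=0$ of Theorem~\ref{Th4}, and the proofs are different.

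\Par{1.3} The results are stated in Section~2, and Section~3 lists what we need about the Langlands equivalence.

Sections~4--6 deal with $m\in\{n,n+1\}$. We extend Lysenko's Hecke property to the Ran space and combine it with the Whittaker compatibility of \cite{LL2}. This determines the quasi-coherent part of the answer. To control the rest, we give a criterion in terms of stalks for the Langlands transform of a non-compact complex to be bounded below (Proposition~\ref{Pp_bounded}). The theta-kernel satisfies it for these two values of $m$.

Sections~7--8 lower the rank of the smaller group, one step at a time. Over an open substack of finite type, each theta-kernel is a constant term of the previous one, taken in large degree. We show that the $L$-sheaves have the same property. The tool is a spectral version of the exchange of roots used for Rankin--Selberg integrals (cf.\ \cite{GRS}).

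\Sect{2. Main results}

\noindent 2.1 {\scshape Notation} Let $X$ be a smooth projective connected curve of genus $g$ over $\CC$. Fix $x\in X$ and a square root of the canonical bundle $\Omega$. Write $\D(\cY)$ for the DG-category of $D$-modules on a stack $\cY$. We call an object \emph{holonomic} if it is bounded with holonomic cohomology on each open substack of finite type. For such objects and their colimits we use the topological notation $f^*,f_!,\otimes$. The constant sheaf $\CC$ has $*$-fibres in degree zero. We write $K\approx K'$ if $K\simeq K'[c]$ for an integer $c$, the same on all connected components.

For an affine algebraic group $R$, let $\LS_R$ be the derived stack of de Rham $R$-local systems on $X$. A homomorphism $f$ and the induced map of these stacks are denoted by the same letter, and $f_*,f^!$ are the functors on $\IndCoh$. If $R'\to R$ is surjective, then $\LS_{R'\times_RR''}=\LS_{R'}\times_{\LS_R}\LS_{R''}$, so base change applies.

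A character $\nu$ of $R$, applied to the fibre at $x$, gives a line bundle on $\LS_R$. Write $F\langle\nu\rangle$ for the twist of $F$ by it. A central $\Gm\subset R$ decomposes $\IndCoh(\LS_R)$ according to \emph{weights}, and $\cO\langle\nu\rangle$ has weight $\nu|_{\Gm}$.

For a connected reductive group $\bG$ we have the equivalence of \cite{GLC},
$$
\LL=\LL_{\bG}:\D(\Bun_{\bG})\simeq\IndCoh_{\Nilp}(\LS_{\check\bG}).
$$
Let $\Psi$ be the right adjoint of the inclusion $\IndCoh_{\Nilp}\subset\IndCoh$.

\Par{2.2 {\scshape Theta-sheaf}} Using $\Omega^{1/2}$, view the points of $\Bun_G$ as bundles $M$ with an $\Omega$-valued symplectic form. Points of $\Bun_H$ are denoted $V$. Put $\delta(E)=\det\RG(X,E)$.

The theta-sheaf $\Aut$ of \cite{L1} lives on the gerbe of square roots of $\delta(\cM)$ over the stack of $\Omega$-symplectic bundles $\cM$. As in (\cite{Ly}, Section~2.4.1), let
$$
\Theta=\Aut_{G,H}\in\D(\Bun_G\times\Bun_H)
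$$
be its shifted $*$-inverse image under $(M,V)\mapsto M\otimes V$. The square root used is $\cB=\delta(V)^n\otimes\delta(M)^m$, up to a constant line. We allow $mn=0$, in which case $\Theta$ is constant.

Miraculous duality \cite{Ga2} identifies $\D(\Bun_{\bG})$ with its dual, the unit being $\Delta_!\CC$. So $\Theta$ defines continuous functors
$$
F_G:\D(\Bun_H)\to\D(\Bun_G),\qquad F_H:\D(\Bun_G)\to\D(\Bun_H).
$$
On objects with nilpotent singular support, in particular on Hecke eigensheaves, they agree up to a shift with the functors $K\mapsto\pr_!(\Theta\otimes\pr^*K)$ of \cite{Ly}; see \cite{AGKRRV2}.

Set $(A,B)=(H,G)$ and $r=n-m$ if $m\le n$. Set $(A,B)=(G,H)$ and $r=m-n-1$ if $m>n$. In both cases
$$
\check B=\SO_N,\qquad\check A=\SO_{N-2r-1}.
$$
We assume $N\ge3$, the remaining cases being class field theory.

\Par{2.3 {\scshape The cases $m=n$ and $m=n+1$}} Here $r=0$. Let $\kappa:\check A\hookrightarrow\check B$ be the standard inclusion.

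\begin{Th}\label{Th1}
For $r=0$ one has $\LL_B\circ F_B\approx\Psi\circ\kappa_*\circ\LL_A$ and $\LL_A\circ F_A\approx\Psi\circ\kappa^!\circ\LL_B$.
\end{Th}

This is a consequence of the following description of the kernel.

\begin{Th}\label{Th2}
For $r=0$ one has $\LL_{B\times A}(\Theta)\approx\Psi((\kappa,\id)_*\,\omega_{\LS_{\check A}})$.
\end{Th}

For a local system $\sigma$, viewed as a point of $\LS$, put $\Aut_\sigma=\LL^{-1}\Psi(\sigma_*\CC)$. An irreducible local system for a semisimple group is a smooth closed point, so Theorem~\ref{Th1} gives the following.

\begin{Cor}
Let $r=0$ and $A\ne\SO_2$. If $\sigma$ is an irreducible $\check A$-local system, then $F_B(\Aut_\sigma)\approx\Aut_{\kappa(\sigma)}$. In particular, this lift is nonzero.
\end{Cor}

\Par{2.4 {\scshape The general case}} Write the standard representation of $\check B$ as an orthogonal sum $(E\oplus E^*)\oplus\CC z\oplus V_0$. Here $E$ is isotropic with basis $e_1,\dots,e_r$, and $\check A=\SO(V_0)$. Put $e_{r+1}=z$. Let $Q_r\subset\check B$ be the subgroup preserving $E$ and fixing $z$ modulo $E$. It comes with homomorphisms
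$$
\rho:Q_r\to\Mir,\qquad\pi=(\pi_B,\pi_A):Q_r\to\check B\times\check A.
$$
The map $\rho$ is the action on $E\oplus\CC z$. It is onto the group $\Mir\subset\GL_{r+1}$ of matrices with last row $(0,\dots,0,1)$. The map $\pi_B$ is the inclusion, and $\pi_A$ is the action on $(E\oplus\CC z)^\perp/E=V_0$.

Let $\Bes_r\subset Q_r$ be the preimage of the upper triangular matrices. This is the Bessel subgroup, extended by $\Gm^r$. Let $\Aff=\Gm\ltimes\Ga$ be the Borel subgroup of $\PGL_2$. The $2\times2$ blocks on the indices $(i,i+1)$ define
$$
\chi=(\chi_1,\dots,\chi_r):\Bes_r\to\Aff^r.
$$

On the derived stack $(0\times_{\mathbb A^1}0)/\Gm$, the skyscraper $\CC$ has a canonical map $u:\CC\to\CC\langle-1\rangle[2]$. The colimit of its iterates is the \emph{spectral exponential sheaf} (\cite{BZSV}, Section~11.6; \cite{Su}, Section~2.3). Take its $!$-inverse image to $\LS_{\Ga}/\Gm$ under the trace map $\LS_{\Ga}=\RG_{dR}(X)[1]\to H^2_{dR}(X)[-1]$, and then the direct image to $\LS_{\Aff}$. Call the result $\se$. By construction $\se\langle1\rangle\approx\se$.

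\begin{Def}
Put $\cE_r=\chi^!(\se^{\boxtimes r})\in\IndCoh(\LS_{\Bes_r})$. The \emph{Bessel $L$-sheaf} is $\cL_r=\pi_*\cE_r\in\IndCoh(\LS_{\check B}\times\LS_{\check A})$.
\end{Def}

The torus $\Gm^r$ takes the place of the shearing in \cite{BZSV}. Conjugation by $\on{O}(V_0)$ preserves $\Bes_r$ and $\chi$, and one of $N,\dim V_0$ is odd. Hence $\cL_r$ is invariant under conjugation by $\on{O}_N\times\on{O}(V_0)$. In particular, it is invariant under the Chevalley involution of either factor.

\begin{Th}\label{Th3}
For all $m,n$ one has, functorially in $K$,
$$
\LL_BF_B(K)\approx\Psi\,\pi_{B*}(\cE_r\otimes^!\pi_A^!\LL_AK),\qquad
\LL_AF_A(K)\approx\Psi\,\pi_{A*}(\cE_r\otimes^!\pi_B^!\LL_BK).
$$
\end{Th}

All the preceding statements follow from our main result.

\begin{Th}\label{Th4}
For all $m,n$ one has $\LL_{B\times A}(\Aut_{G,H})\approx\Psi(\cL_r)$.
\end{Th}

\Sect{3. Preliminaries}

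\noindent 3.1 {\scshape The Langlands equivalence} The category $\IndCoh_{\Nilp}$ has a t-structure compatible with filtered colimits. The projections $\IndCoh\to\IndCoh_{\Nilp}\to\QCoh$ are t-exact, and are equivalences on bounded below objects \cite{AG}. Write $\LL^c$ for $\LL$ followed by the projection to $\QCoh$. The functor $\LL$ is compatible with products of groups, and has the following properties.

\Par{(L1)} It is linear for the action $\star$ of $\QCoh(\LS_{\check\bG})$ on $\D(\Bun_{\bG})$. The functor $\Loc:\Rep(\check\bG)_{\Ran}\to\QCoh(\LS_{\check\bG})$ has a continuous fully faithful right adjoint, and $\Loc(\cV)\star{-}$ is the Hecke functor of $\cV$ (\cite{Ga1}, Section~4).

\Par{(L2)} Let $\cP=\cP_{\bG}$ be the vacuum Poincar\'e sheaf, the $!$-direct image of the Whittaker character sheaf. Put $\coeff=\RHom(\cP,-)$. Then $\LL(\cP)\approx\cO$ and $\coeff\approx\RG\circ\,\LL^c$.

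\Par{(L3)} The functor $\LL^c[-c]$ is left t-exact for some $c$ (\cite{GLC}, I, Theorem~2.1.2).

\Par{(L4)} For a parabolic $\bP$ with Levi quotient $\bM$, write $p,q$ for the usual maps on either side. Put $\Eis=p_!q^*[\on{dim.rel}q]$ and $\Eis^s=p_*q^*$. Then $\LL_{\bG}\Eis\approx\Eis^s\LL_{\bM}$, up to a translation on $\Bun_{\bM}$ by $\pm2\rho_{\bP}(\Omega^{1/2})$ (\cite{GLC}, III, Theorem~14.2.2). Translations by torsors under the connected center of $\bM$ correspond to twists by line bundles. The functor $q_!p^*$ for $\bP$ is right adjoint to $p_!q^*$ for the opposite parabolic \cite{DG2}.

One sign will matter. Let $\bP$ stabilize an isotropic line $L$, and let the center $\Gm$ of the dual Levi act with weight one on the isotropic line stabilized by $\check\bP$. Then the component $\deg L=d$ corresponds to the weight $-d+\on{const}$. (To check the sign, take $\check\bG=\PGL_2$ and $g>0$. Then $\coeff\circ\Eis$ vanishes for $d\gg0$, while $\RG\circ\Eis^s$ vanishes exactly in the negative weights.)

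\Par{(L5)} The functor $\LL$ takes miraculous duality to Serre duality, up to a shift and the Chevalley involution (\cite{Su}, Section~2.2; see also Remark~\ref{Rem_group}).

\begin{Lm}\label{Lm_Psi}
Let $\CT^s=q_*p^!$ be the right adjoint of $\Eis^s$ on $\IndCoh$. Then $\Psi\CT^s\Psi\simeq\Psi\CT^s$ and $\Eis^s\Psi\simeq\Psi\Eis^s$.
\end{Lm}
\begin{proof}
The functor $\Eis^s$ preserves nilpotent singular support (\cite{AG}, Section~13.2). Passing to right adjoints gives the first claim.

For the second, we must show that $\Eis^s$ preserves $\ker\Psi$, which is the annihilator of $\IndCoh_{\Nilp}$ under Serre duality. The functor dual to $\CT^s$ is $p_*q^!$. It differs from $\Eis^s$ by a shift and a line bundle on $\LS_{\check\bM}$. So it suffices to show that $\CT^s$ preserves nilpotent singular support. We use the estimates of (\cite{AG}, Sections~7.1 and 8.4).

Let $Y$ classify $\check\bG$-local systems with a $\check\bP$-reduction of the fibre at $x$. Factor $p$ as a closed immersion $i:\LS_{\check\bP}\to Y$ followed by a smooth map $f$. Singular covectors on $Y$ are horizontal sections of the coadjoint bundle. Let $\Lambda$ be the closed set of those that vanish at $x$ on the nilradical $\check\gu$.

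The functor $i_*q^*$ lands in $\IndCoh_\Lambda(Y)$. So $q_*i^!=q_*i^!\Psi_\Lambda$, where $\Psi_\Lambda$ is the corresponding projection. For nilpotent $F$, the object $\Psi_\Lambda f^!F$ has singular support in $\Lambda\cap\Nilp$. Over $\LS_{\check\bP}$ a section from this set vanishes on $\check\gu$ at all points of $X$, and defines a nilpotent covector for $\check\bM$. The estimates for $i^!$ and $q_*$ now give the claim.
\end{proof}

\begin{Lm}\label{Lm_glue}
Let $\cY$ be an increasing union of open substacks $U_i$ of finite type, and $K,K'\in\D(\cY)$ with $K$ holonomic. If $K|_{U_i}\simeq K'|_{U_i}$ for all $i$, then $K\simeq K'$.
\end{Lm}
\begin{proof}
The isomorphisms over $U_i$ form a torsor under the units of the finite-dimensional algebra $\on{End}(K|_{U_i})$. Those that extend to $U_j$ form a coset of a closed subgroup, and these cosets stabilize as $j$ grows. So there is a compatible system of isomorphisms. It lifts to a map $K\to K'$ by the Milnor exact sequence.
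\end{proof}

\Par{3.2 {\scshape Theta-sheaves}} The papers \cite{L1}, \cite{LL1}, \cite{Ly} treat $\ell$-adic sheaves in odd characteristic. We take from them only statements about finitely many complexes of geometric origin on a stack of finite type: perversity, vanishing of a $\Hom$, or existence of an isomorphism. Such statements pass to $\CC$ by spreading out (\cite{BBD}, Section~6.1) and the Riemann--Hilbert correspondence.

Let $L_0$ be a lagrangian in a finite-dimensional symplectic space. Over the variety of lagrangians $R$, consider the gerbe of square roots of $\det R\otimes\det L_0$. On the stratum $\dim(R\cap L_0)=i$, the square root $\det(R\cap L_0)$ defines a rank one local system on the gerbe. Let $S=S^+\oplus S^-$ be the sum of its intermediate extensions for $i=0$ and $i=1$. The sheaf $\Aut$ is defined in the same way from the square roots $\det H^0(X,\cM)$. We use the following facts from \cite{L1}, \cite{LL1}.

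\Par{(T1)} The $*$-restriction of $S$ or $\Aut$ to the $i$-th stratum is the above local system, placed in degree $i+\on{const}$.

\Par{(T2)} The sheaf $S$ is compatible with reduction by an isotropic subspace of $L_0$ meeting $R$ trivially. For $D=kx$, over the locus $H^0(\cM(-D))=0$, the sheaf $\Aut$ is the shifted inverse image of $S$ for the lagrangians $H^0(\cM(D))$ and $\cM/\cM(-D)$ in $\cM(D)/\cM(-D)$.

\Par{(T3)} Under direct sums, $S$ and $\Aut$ restrict to $S\boxtimes S$ and $\Aut\boxtimes\Aut$, up to a shift. (Locally $R$ is the graph of a quadratic form on $L_0$ and $S$ is its Gauss integral, so this is the K\"unneth formula.)

\Sect{4. Hecke property over the Ran space}

\noindent 4.1 In this section $r=0$. Subscripts on $\star$ indicate which group acts.

\begin{Pp}\label{Pp_Ran}
There is an isomorphism $F\star_B\Theta\simeq(\kappa^*F)\star_A\Theta$ functorial in $F\in\QCoh(\LS_{\check B})$.
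\end{Pp}

For a nonempty finite set $I$, let $\cY_I$ classify the following data:
\begin{itemize}
\item a point $x_I\in X^I$ and a $G\times H$-torsor $(M,V)$ on its formal neighbourhood;
\item a discrete lagrangian lattice $R$ in the space of sections of $M\otimes V$ on the punctured neighbourhood;
\item a square root of $\det(M\otimes V:R)$.
\end{itemize}
For one fixed point this is the stack of (\cite{Ly}, Section~8.2). We define sheaves on it as there, by approximating it with lagrangian grassmannians. By (T2) we get a perverse sheaf $S_I=S_I^+\oplus S_I^-$ on $\cY_I$.

The monoidal categories $\Rep(\check B^I)$ and $\Rep(\check A^I)$ act on $\D(\cY_I)$ by commuting Hecke functors. They modify $(M,V)$ to $(M',V')$ at $x_I$, keep $R$, and change the square root by $\det(M:M')^m\otimes\det(V:V')^n$, as in (\cite{Ly}, Section~8.2.4).

Taking $R=H^0(X-x_I,M\otimes V)$ and the square root $\cB$ gives a map
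$$
\xi_I:X^I\times\Bun_G\times\Bun_H\to\cY_I.
$$
The Hecke correspondences on the source are the base changes of those on $\cY_I$, so $\xi_I^*$ commutes with Hecke functors. We also have $\xi_I^*S_I\approx\CC\boxtimes\Theta$, compatibly with the diagonals of $X^I$. Indeed, the inverse image in (T2) does not change when $D$ is enlarged, so (T2) holds for any effective divisor, and in families. The isomorphism with $\Aut$ is one of intermediate extensions, and is normalized on the strata $i=0,1$.

\begin{Lm}\label{Lm_local}
Let $W$ and $V$ be finite-dimensional representations of $\check A^I$ and $\check B^I$.

\noindent i) The complex $W\star_AS_I^\pm$ is perverse and ULA over $X^I$. The functor $W\mapsto W\star_AS_I^\pm$ to perverse sheaves is fully faithful.

\noindent ii) There exists an isomorphism $V\star_BS_I^\pm\simeq\Res(V)\star_AS_I^\pm$.
\end{Lm}
\begin{proof}
The central element $-1\in G$ acts on $S_I^\pm$ by $\pm1$ and commutes with Hecke functors. So all morphisms respect the decomposition by sign.

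\Step1 Consider the fibre over a point with distinct coordinates. By Section~3.2 we may argue in odd characteristic. Take the Schr\"odinger model in which $A$ acts linearly, with its basic object $I_0$, and form the external product over $I$. There is a t-exact functor $\cF$ from this model to sheaves on the fibre. It sends $I_0$ to $S_I$, commutes with Hecke functors, and is compatible with the change to the model in which $B$ acts linearly (\cite{Ly}, Section~8.2.5 and Appendix~A).

So ii) on the fibre follows from (\cite{Ly}, Theorem~7). By (\cite{Ly}, Sections~6.3.1--6.3.2), for $W$ irreducible $W\star I_0$ is an irreducible perverse sheaf, different from $I_0$ if $W$ is nontrivial. This gives perversity. By adjunction, full faithfulness reduces to
$$
\Hom(W\star S_I,S_I^\pm)=0\qquad\text{for $W$ irreducible and nontrivial.}
$$

Let $Y$ be a large finite-dimensional approximation of the space of the model, and $\sq:Y\to\on{Sym}^2Y$ the squaring map. On the cell of lagrangians transversal to the polarization, $\cF(K)$ is the Fourier transform of $\sq_!K$ \cite{LL1}. Both $S^\pm$ are irreducible and nonzero on this cell. A nonzero map $W\star S_I\to S_I^\pm$ would thus give a common constituent of $\sq_!(W\star I_0)$ and $\sq_!I_0$, not supported at the origin. Away from the origin $\sq$ is an \'etale double cover of its image. Pulling back, we would get $W\star I_0\simeq I_0$, a contradiction.

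\Step2 Over the locus of distinct points, $\cY_I$ is the twist of the above fibre by the torsor of formal coordinates. Our sheaves are equivariant for the connected group of coordinate changes. They are perverse, so any isomorphism between them is equivariant. Hence ii) holds over this locus.

The sheaf $S_I$ is ULA over $X^I$, and Hecke functors preserve this property. The fibres over the diagonals are perverse by Step~1 for smaller $I$. So both sides of ii) are ULA perverse sheaves, and are therefore the intermediate extensions from the locus of distinct points. This proves ii). Restriction to a fibre in that locus is faithful on these sheaves, so i) follows as well.
\end{proof}

\Par{4.2} \emph{Proof of Proposition~\ref{Pp_Ran}.}
\Step1 Fix a sign, and let $\cC_I$ be the image of the functor in Lemma~\ref{Lm_local}~i). It is free of rank one over $\Rep(\check A^I)$ and stable under the commuting action of $\Rep(\check B^I)$. As in (\cite{Ly}, Section~6.4), this gives monoidal functors $a_I:\Rep(\check B^I)\to\Rep(\check A^I)$ with canonical isomorphisms
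\begin{equation}\label{eq_a}
V\star_BS_I^\pm\simeq a_I(V)\star_AS_I^\pm.
\end{equation}
They are compatible with restriction to the diagonal of any surjection $I\to J$.

Write $a$ for $a_I$ with $|I|=1$. For $V\in\Rep(\check B)$, let $V_i$ be $V$ viewed as a representation of the $i$-th factor. By Lemma~\ref{Lm_local}~ii), only the $i$-th factor acts on $a_I(V_i)$. Restriction to the main diagonal therefore identifies $a_I(V_i)$ with $a(V)_i$.

\Step2 We claim that for $i\ne j$ the functor $a_I$ respects the commutativity isomorphism $V_i\otimes V'_j\simeq V'_j\otimes V_i$. We may assume $I=\{i,j\}$ and work over two distinct points $y,y'$.

Pull back under the direct sum map $\cY_y\times\cY_{y'}\to\cY_{(y,y')}$, and take the summand with signs $(+,\pm)$. By (T3) this operation sends $S_I^\pm$ to $S^+\boxtimes S^\pm$, up to a shift. It commutes with Hecke functors, so it is faithful on $\cC_I$. Since $\on{End}(S^\pm)=\CC$, the isomorphisms (\ref{eq_a}) for $V_i$ and $V'_j$ take the forms $\alpha\boxtimes\id$ and $\id\boxtimes\beta$. These commute, which proves the claim.

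It follows that $a$ is symmetric monoidal, and that $a_I=a^{\boxtimes I}$ compatibly with all surjections. So $a$ is the restriction along a homomorphism $\check A\to\check B$, whose underlying representation is isomorphic to that of $\kappa$. This homomorphism is conjugate to $\kappa$ under $\on{O}_N$. It is conjugate to $\kappa$ under $\SO_N$ too, because a reflection centralizes $\kappa$. Thus $a\simeq\Res$ as a tensor functor.

\Step3 Adding the two signs, we get isomorphisms $V\star_BS_I\simeq\Res(V)\star_AS_I$ natural in $V$ and in $I$. No higher coherences are needed, since ULA perverse sheaves form ordinary categories stable under shifted restriction to diagonals.

Now apply $\xi_I^*$. The category $\Rep(\check B)_{\Ran}$ is the colimit of $\Rep(\check B)^{\otimes I}\otimes\D(X^J)$ over surjections $I\to J$. So we obtain
$$
\Loc(\cV)\star_B\Theta\simeq\kappa^*\Loc(\cV)\star_A\Theta
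$$
functorially in $\cV\in\Rep(\check B)_{\Ran}$. It remains to precompose with the right adjoint of $\Loc$. \qed

\Sect{5. A boundedness criterion}

\noindent 5.1 The functor $\LL^c$ has a large kernel, but it determines $\LL(K)$ when the latter is bounded below. In (\cite{GLC}, I) this is used for compact $K$. The theta-kernel is not compact, so we need another criterion.

\begin{Pp}\label{Pp_bounded}
Let $K\in\D(\Bun_{\bG})$ be holonomic. Assume there is $c$ such that the $*$-fibre of $K$ at each $\CC$-point $\cF$ lies in degrees $\ge\dim\Aut(\cF)-c$. Then $\LL(K)$ is bounded below.
\end{Pp}
\begin{proof}
\Step1 Let $i:Z\to\Bun_{\bG}$ be a locally closed substack of finite type. We show that there is $c_Z$ such that $\LL(i_!K')$ lies in degrees $\ge-c_Z$ for every holonomic $K'$ on $Z$ with fibres in degrees $\ge0$.

The functor $i_*$ has finite amplitude, because $\Bun_{\bG}$ has affine diagonal and its open substacks of finite type have finite coherent cohomological dimension. By duality the same holds for $i_!$ on holonomic complexes. By (L3), $\LL^c(i_!K')$ lies in degrees $\ge-c_Z$ for some $c_Z$. Hence $\tau^{<-c_Z}\LL(i_!K')$ has zero image in $\QCoh$. To see that this truncation vanishes, it suffices to show that
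\begin{equation}\label{eq_orth}
\RHom(\cA,i_!K')=0\quad\text{whenever}\quad\LL^c(\cA)=0.
\end{equation}
Such an $\cA$ has no maps to compact objects, since $\LL(\cA)$ is infinitely connective and $\LL$ takes compact objects to coherent ones.

Choose a $\GL_k$-torsor $f:Z'\to Z$ with $Z'$ a scheme. Then $f_*\CC\approx f_!\CC$, so $i_!f_*f^*K''$ is compact for any holonomic $K''$. Put $K_0=K'$, and let $K_{j+1}$ be the fibre of $K_j\to f_*f^*K_j$. The $*$-fibres of $K_j$ lie in degrees $\ge2j$, so $\lim_ji_!K_j=0$. The maps $i_!K_{j+1}\to i_!K_j$ have compact cones, so they induce isomorphisms on $\RHom(\cA,-)$. This proves (\ref{eq_orth}).

\Step2 Let $i_\lambda:\Bun_{\bG}^{(\lambda)}\to\Bun_{\bG}$ be the Harder--Narasimhan stratum of a dominant rational coweight $\lambda$ (cf.\ \cite{DG1}). Let $\bP$ be the standard parabolic whose Levi $\bM$ has as simple roots those $\alpha$ with $\langle\lambda,\alpha\rangle\le2g$. Let $\gu$ be its nilradical. The stratum is the preimage of $\Bun_{\bM}^{(\lambda)}$ in $\Bun_{\bP}$.

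All slopes of the bundle attached to $\gu$ exceed $2g$, so its $H^1$ vanishes. Hence $q:\Bun_{\bG}^{(\lambda)}\to\Bun_{\bM}^{(\lambda)}$ is a unipotent gerbe of relative dimension $-h$, where $h=h^0(\gu)\le\dim\Aut(\cF)$ for $\cF$ in the stratum. We can therefore write $i_\lambda^*K=q^*K_\lambda[-h]$, and the fibres of $K_\lambda$ lie in degrees $\ge-c$. Extending $K_\lambda$ by zero, we get
$$
i_{\lambda!}i_\lambda^*K\simeq\Eis(K_\lambda).
$$

Up to translations by the connected center of $\bM$, only finitely many strata $\Bun_{\bM}^{(\lambda)}$ occur. These translations are t-exact on the spectral side. By Step~1, the objects $\LL_{\bM}(K_\lambda)$ are bounded below uniformly in $\lambda$.

The functor $\Eis^s$ has bounded amplitude on the left, since $q$ is quasi-smooth on the spectral side. By Lemma~\ref{Lm_Psi} this also holds on $\IndCoh_{\Nilp}$. So, by (L4), the objects $\LL(i_{\lambda!}i_\lambda^*K)$ are uniformly bounded below. Finally, $\LL(K)$ is a filtered colimit of finite extensions of these objects.
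\end{proof}

\Par{5.2} We now check the criterion for the theta-kernel.

\begin{Lm}\label{Lm_estimate}
If $r=0$, then $\LL(\Theta)$ is bounded below.
\end{Lm}
\begin{proof}
By (T1) we must bound $h^0(M\otimes V)-\dim\Aut(M)-\dim\Aut(V)$ from below. Let $\pm a_1,\dots,\pm a_n$ and $\pm b_1,\dots,\pm b_m$ be the slopes of $M\otimes\Omega^{-1/2}$ and $V$, with $a_i,b_j\ge0$. For a bundle of given rank, $h^0$ differs from the sum of the positive slopes by a bounded amount. Slopes add under tensor products. So, up to a bounded error, our quantity is
$$
2\sum_{i,j}\max(a_i,b_j)-\sum_{i,j}\max(a_i,a_j)-\sum_ia_i-\sum_{i,j}\max(b_i,b_j)+\sum_jb_j.
$$
Put $s(t)=\#\{i:a_i\le t\}-\#\{j:b_j\le t\}$. Writing each term as an integral of an indicator function, we find that this expression equals
$$
\int_0^\infty\big(s(t)(s(t)+1)-(n-m)(n-m+1)\big)\,dt.
$$
For $m\in\{n,n+1\}$ the integrand is $s(s+1)$, which is nonnegative because $s$ is an integer.
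\end{proof}

\Sect{6. The theta-kernel for $m=n$ and $m=n+1$}

\noindent 6.1 There are two Whittaker functionals to compare. Besides $\coeff$, we have $\ell(K)=\RG_c(\Bun_B,\cP_B\otimes K)$ for ind-holonomic $K$. Write $\ell\boxtimes\id$ for its version over a base. Propositions~1 and 2 of \cite{LL2}, which hold for $D$-modules as stated in the introduction there, give for $r=0$
\begin{equation}\label{eq_LL}
(\ell\boxtimes\id)(\Theta)\approx\cP_A.
\end{equation}

Lin's theorem \cite{Lin} says that $(\coeff\otimes\id)(\Delta_!\CC)\approx\cP_B$. By adjunction we get a map $\cP_B\boxtimes\cP_B\to\Delta_!\CC[c]$. Convolve it with an ind-holonomic $K$ on $\Bun_B\times Z$, and use adjunction again. This gives a natural map
$$
w_K:(\ell\boxtimes\id)(K)\to(\coeff\otimes\id)(K)[c].
$$
For $Z$ a point and $K$ with nilpotent singular support, $w_K$ is an isomorphism. Indeed, by \cite{AGKRRV2} the functor $\RG_c(K\otimes-)$ is then both defined and codefined by a kernel, so it commutes with $\coeff$ in the other variable (cf.\ \cite{FR}, Section~8). By the K\"unneth formula (\cite{AGKRRV1}, Theorem~16.3.3), $w_K$ is also an isomorphism for every $K$ on $\Bun_B\times\Bun_A$ with nilpotent singular support.

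\Par{6.2} \emph{Proof of Theorem~\ref{Th2}.}
\Step1 Put $\cK=\LL^c(\Theta)$ and $\cT=\pr_{A*}\cK\in\QCoh(\LS_{\check A})$. By Proposition~\ref{Pp_Ran} and (L1),
$$
\pr_{A*}(\pr_B^*F\otimes\cK)\simeq\kappa^*F\otimes\cT
$$
functorially in $F\in\QCoh(\LS_{\check B})$. A quasi-coherent kernel is determined by the functor it defines, so $\cK\simeq(\kappa,\id)_*\cT$. By (L2), $\cT\approx\LL_A^c(\coeff\otimes\id)(\Theta)$. In view of (\ref{eq_LL}), $\LL_A^c(w_\Theta)$ is a map from a shift of $\cO$ to $\cT$.

\Step2 We show that this map is an isomorphism. It suffices to do so on the fibre at each geometric point $\sigma$ of $\LS_{\check A}$. Our constructions commute with extension of the ground field, so we may assume that $\sigma$ is rational. Let $k_\sigma\in\QCoh(\LS_{\check A})$ be the direct image of the ground field. We must show that $k_\sigma\star_Aw_\Theta$ is an isomorphism.

The functor $k_\sigma\star_A{-}$ is Beilinson's projector, an integral Hecke functor with ind-holonomic kernel \cite{AGKRRV1}. Such functors are both defined and codefined by kernels (\cite{AGKRRV2}, Section~1.1). They thus commute with the operations in the $B$-variable that define $w$, and $k_\sigma\star_Aw_\Theta=w_{k_\sigma\star_A\Theta}$.

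Now $k_\sigma$ is a direct summand of $\kappa^*k_{\kappa(\sigma)}\otimes k_\sigma$. By Proposition~\ref{Pp_Ran}, $k_\sigma\star_A\Theta$ is a direct summand of $(k_{\kappa(\sigma)}\boxtimes k_\sigma)\star\Theta$. The latter is a Hecke eigensheaf for $B\times A$, so it has nilpotent singular support (\cite{AGKRRV1}, Section~14). Section~6.1 applies, and $\cT\approx\cO$.

\Step3 The stack $\LS_{\check A}$ has trivial canonical bundle, so $\omega\approx\cO$. Thus the two sides of Theorem~\ref{Th2} have the same image in $\QCoh$, up to a shift. The right side is bounded below, since $(\kappa,\id)$ is affine. The left side is bounded below by Lemma~\ref{Lm_estimate}. Hence they are isomorphic up to a shift. \qed

\begin{Rem}\label{Rem_group}
The same method proves (L5). The kernel $\Delta_!\CC$ intertwines the two Hecke actions through the Chevalley involution, and $\cT\approx\cO$ by Lin's theorem. Its fibre at $(\cF,\cF)$ is $\RG_c(\Aut\cF)$, which lies in degrees $\ge2\dim\Aut\cF-\dim\bG$. So Proposition~\ref{Pp_bounded} applies to it.
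\end{Rem}

\Sect{7. Spectral unfolding}

\noindent 7.1 Let $K$ be a connected solvable group with Lie algebra $\gk$ and maximal torus $T_K$. Write $\Gtr$ for local cohomology on $\LS_K$ along the locus where the induced $T_K$-local system is trivial. Note that $\Gtr\se=\se$.

Let $\sH=H^1_{dR}(X)$ with its symplectic form $\langle\,,\rangle$. Let $\cZ_K=\mu^{-1}(0)/K$, where $\mu:\sH\otimes\gk\to\gk$ is $y\mapsto\frac12[y,y]$ and the zero locus is derived. The completion of $\LS_K$ along the above locus is isomorphic to the completion of $\cZ_K$ along the locus where the toral part of $y$ vanishes. Indeed, trivialize the fibre at $x$. The two completions become the Maurer--Cartan functors, with coefficients in $\gk$ and infinitesimal toral part, of the augmentation ideals of $\RG_{dR}(X)$ and $H^*_{dR}(X)$. These agree because $X$ is formal (cf.\ \cite{GM}). The isomorphism is functorial in $K$. So objects in the image of $\Gtr$ may be computed on $\cZ_K$.

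Koszul duality identifies $\IndCoh(\cZ_K)$ with graded $K$-equivariant quasi-coherent matrix factorizations of
$$
w(y,\zeta)=\zeta(\mu(y))\qquad\text{on}\quad(\sH\otimes\gk)\times\gk^*.
$$
Up to twists by characters and shifts, it has the following properties (\cite{To}, Sections~2.3--2.4).
\begin{itemize}
\item For $T_K\subset K'\subset K$, the direct image is the inverse image along $\gk^*\to\gk'^*$, followed by the direct image from $((\sH\otimes\gk')\times\gk^*)/K'$.
\item For a surjection $K\to K''$, the inverse image is the inverse image along $\sH\otimes\gk\to\sH\otimes\gk''$, followed by the direct image along $\gk''^*\subset\gk^*$.
\item For $K=\Aff$, write $y=(h,c)$ and $\zeta=(\tau,u)$, with $h,\tau$ the toral parts. Then $w=u\langle h,c\rangle$, and $\se$ is the structure sheaf of $\{h=0,\ u\ne0\}$.
\end{itemize}
We also use the following standard fact. If $w$ is a perfect pairing of two groups of coordinates $a$ and $b$, then $\cO_{\{a=0\}}$ and $\cO_{\{b=0\}}$ agree up to a character and a shift. Both are represented by the Koszul factorization.

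\begin{Lm}\label{Lm_exchange}
Let $K$ be the upper triangular subgroup of $\PGL_3$. Let $i_\alpha:K_\alpha\to K$ and $i_\beta:K_\beta\to K$ be the subgroups where the entry $(2,3)$, respectively $(1,2)$, vanishes. Write $\chi$ for the map from either of them to $\Aff$ given by the block $(1,3)$. Then for some character $\nu$,
$$
i_{\alpha*}\Gtr\chi^!\se\approx(i_{\beta*}\Gtr\chi^!\se)\langle\nu\rangle.
$$
\end{Lm}
\begin{proof}
Let $\alpha,\beta,\gamma=\alpha+\beta$ be the roots of $K$, so that $K_\alpha=T_KU_\alpha U_\gamma$. Write $y=(h,a,b,c)$ and $\zeta=(\tau,\xi,\eta,u)$ for the components along the torus and the three roots. By the rules above, $i_{\alpha*}\chi^!\se$ is the direct image of the structure sheaf of
$$
\{\gamma(h)=0,\ b=0,\ \tau\in\CC\gamma,\ \xi=0,\ u\ne0\}/K_\alpha.
$$
For $K_\beta$ the conditions $b=\xi=0$ are replaced by $a=\eta=0$.

The groups $U_\alpha$ and $U_\beta$ translate $\eta$ and $\xi$, respectively, by multiples of $u$. Hence
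$$
\{u\ne0\}/K=\{u\ne0,\ \xi=\eta=0\}/T_KU_\gamma.
$$
On this slice our two objects are the structure sheaves of the subvarieties $\{b=0\}$ and $\{a=0\}$ of $\{\gamma(h)=0,\ \tau\in\CC\gamma\}$. There $w=u\langle a,b\rangle$, so they agree up to a character and a shift. Now apply $\Gtr$.
\end{proof}

\begin{Lm}\label{Lm_unfold}
Let $\iota:\Gm\to\Aff$ and $q:\Aff\to\Gm$ be the inclusion and the projection. There are integers $s,c_0$ and an exact triangle
$$
F'\to\iota_*\Gtr\,\omega\to\se[s],
$$
where $F'$ is a colimit of objects $q^!F''$ with $F''\in\IndCoh(\LS_{\Gm})$ of weights $\le c_0$.
\end{Lm}
\begin{proof}
Put $F=\iota_*\Gtr\omega$. Let $F'\to F$ be the colimit of the bar construction, with terms
$$
(q^*q_*)^{k+1}F=q^*\big((q_*\cO)^{\otimes k}\otimes\Gtr\omega\big).
$$
The weights of $q_*\cO$ are $\le0$, and $q^!$ differs from $q^*$ by a shift and a line bundle on $\LS_{\Gm}$. So $F'$ has the required form. The cone of $F'\to F$ is killed by $q_*$, that is, it is right orthogonal to the image of $q^*$.

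The image of $q^*$ consists of factorizations supported on $\{u=0\}$. It generates all of these, because the fibres of $\{u=0\}/\Aff\to\{(h,\tau)\}/\Gm$ are affine spaces modulo a unipotent group. Hence the cone is the localization of $F$ to $\{u\ne0\}$.

The object $\iota_*\omega$ is the direct image of the structure sheaf of $\{c=0,\tau=0\}/\Gm$. The group $\Aff$ acts simply transitively on the covectors with $u\ne0$, so we may restrict to $(\tau,u)=(0,1)$. There $w=\langle h,c\rangle$, the object $\iota_*\omega$ becomes $\cO_{\{c=0\}}$, and $\se$ becomes $\cO_{\{h=0\}}$. So the cone is a shift of $\Gtr\se=\se$.
\end{proof}

\Par{7.2} Let $r\ge1$. Write $T\subset\Mir$ for the diagonal torus and $\epsilon_1,\dots,\epsilon_r$ for its coordinates, and put $\epsilon_{r+1}=0$. For $1\le j\le r$, let $J_j\subset\Mir$ consist of the matrices that are upper triangular for the ordering
$$
2,\dots,j,\ 1,\ j+1,\dots,r+1
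$$
of the indices. Let $R_j\subset J_j$ be the subgroup where the entry $(1,j+1)$ vanishes. The blocks $(i,i+1)$ for $2\le i\le r$ define a homomorphism $\chi':R_j\to\Aff^{r-1}$. For a character $\nu$ of $T$, put
$$
\cW_j(\nu)=\pi_*\rho^!\,(R_j\to\Mir)_*\big(\Gtr\chi'^!(\se^{\boxtimes(r-1)})\langle\nu\rangle\big)\in\IndCoh(\LS_{\check B}\times\LS_{\check A}).
$$
Let $\check P\subset\check B$ be the stabilizer of $\CC e_1$. In the next statement $\Eis^s$ refers to $\check P\times\check A$, and weights refer to the $\Gm$ scaling $e_1$.

\begin{Pp}\label{Pp_unfold}
There is $c_1$ such that for every integer $d$ there is an exact triangle
$$
\cK_d\to\cW_r(-d\epsilon_1)\to\cL_r[s_d],
$$
where $s_d$ is an integer and $\cK_d$ is a colimit of objects $\Eis^s(F)$ with $F$ of weights $\le c_1-d$.
\end{Pp}
\begin{proof}
Let $j\ge2$. The block on the indices $(j,1,j+1)$, together with the blocks $(i,i+1)$ for $i\ne1,j$, defines a surjection $J_j\to K\times\Aff^{r-2}$, with $K$ as in Lemma~\ref{Lm_exchange}. It is an isomorphism on maximal tori. The preimages of $K_\alpha\times\Aff^{r-2}$ and $K_\beta\times\Aff^{r-2}$ are $R_j$ and $R_{j-1}$. By Lemma~\ref{Lm_exchange} and base change, $\cW_j(\nu)\approx\cW_{j-1}(\nu+\nu_j)$ with $\nu_j$ independent of $\nu$. Hence
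$$
\cW_r(-d\epsilon_1)\approx\cW_1(-d\epsilon_1+\nu_0)
$$
for a fixed character $\nu_0$.

We have $\Bes_r=\rho^{-1}(J_1)$, and $R_1$ is the preimage of $\Gm\times\Aff^{r-1}$ under the surjection $J_1\to\Aff^r$. Expand $-d\epsilon_1+\nu_0$ in the basis $\epsilon_i-\epsilon_{i+1}$. Its first coefficient is $c_2-d$, with $c_2$ fixed. The other coefficients contribute only shifts, since $\se\langle1\rangle\approx\se$. Thus
$$
\cW_r(-d\epsilon_1)\approx\pi_*\chi^!\big((\iota_*\Gtr\omega)\langle c_2-d\rangle\boxtimes\se^{\boxtimes(r-1)}\big).
$$

Apply Lemma~\ref{Lm_unfold} to the first factor. The third term of the resulting triangle is a shift of $\cL_r$. The first is a colimit of objects $\pi_*\chi^!(q^!F''\boxtimes\se^{\boxtimes(r-1)})$ with $F''$ of weights $\le c_0+c_2-d$.

The group $\Bes_r$ lies in $\check P$ and contains its unipotent radical $\check U$. The object $\chi^!(q^!F''\boxtimes\se^{\boxtimes(r-1)})$ is the inverse image of an object on $\LS_{\Bes_r/\check U}$ with the same weights as $F''$. By base change, its direct image under $\pi$ is $p_*q^!F$ for the parabolic $\check P\times\check A$, where $F$ again has these weights. Replacing $q^!$ by $q^*$ changes the weights by a constant.
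\end{proof}

\Sect{8. Global theta-lifting for all $m$ and $n$}

\noindent 8.1 Let $r\ge1$. Let $A'$ be the group of the same type as $A$ with rank larger by one. The pair $(A',B)$ has parameter $r-1$; write $\Theta'$ for its theta-kernel. Let $Q\subset A'$ be the stabilizer of an isotropic line $L$, with Levi quotient $\Gm\times A$. Write $p,q$ for the maps attached to the parabolic $B\times Q$.

\begin{Lm}\label{Lm_asympt}
Let $U\subset\Bun_B\times\Bun_A$ be open of finite type. For $d\gg0$, the restriction of $q_!p^*\Theta'$ to $U\times\Pic^dX$ is $\approx\Theta|_U\boxtimes\CC$.
\end{Lm}
\begin{proof}
Write $E_A,E_B$ for the standard bundles, and let $2k$ be the rank of $E_B$. Put $L^-=L^{-1}$ if $A$ is orthogonal, and $L^-=L^{-1}\otimes\Omega$ if $A$ is symplectic.

For $d\gg0$, the map $q$ is a unipotent gerbe over $U\times\Pic^dX$, of dimension depending only on $d$. So, up to a shift, our complex is the $*$-inverse image of $\Theta'$ at the split bundle $L\oplus E_A\oplus L^-$. The corresponding symplectic bundle is $(E_B\otimes E_A)\oplus\cN$, with $\cN=E_B\otimes(L\oplus L^-)$. For $d\gg0$ we have $H^0(\cN)=\RG(X,E_B\otimes L)$, whose dimension depends only on $d$.

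By (T1) and (T3), we obtain a shift of $\Theta\boxtimes\CC$ tensored with the rank one local system that compares two square roots of $\delta(\cN)$. Up to constant lines, these are
$$
\delta(E_B\otimes L)\qquad\text{and}\qquad\delta(E_B)\otimes\delta(L\oplus L^-)^k.
$$
Both are defined on all of $\Bun_B\times\Bun_A\times\Pic^dX$, where invertible functions are locally constant. So the local system is trivial once the two line bundles are isomorphic.

In terms of the Deligne pairing, and up to constant lines,
\begin{gather*}
\delta(E_B\otimes L)\simeq\delta(E_B)\otimes\delta(L)^{2k}\otimes\langle\det E_B,L\rangle,\\
\delta(L^{-1}\otimes\Omega)\simeq\delta(L),\qquad\delta(L^{-1})\simeq\delta(L)\otimes\langle\Omega,L\rangle.
\end{gather*}
Since $\det E_B$ is $\Omega^k$ for $B$ symplectic and $\cO$ for $B$ orthogonal, the two line bundles agree.
\end{proof}

\Par{8.2} \emph{Proof of Theorem~\ref{Th4}.} Fix $B$ and use induction on $r$. The case $r=0$ is Theorem~\ref{Th2}. Let $r\ge1$, and assume that $\LL(\Theta')\approx\Psi(\cL_{r-1})$.

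\Step1 Realize $\check A'$ as $\SO(\CC e_1\oplus\CC e_1^*\oplus V_0)$, and define $\Bes_{r-1}$ using $e_2,\dots,e_r,z$. Let $\check Q\subset\check A'$ be the stabilizer of $\CC e_1$. The preimage of $\check Q$ in $\Bes_{r-1}$ consists of the elements that preserve $E$ and the flag defined by $e_2,\dots,e_r$, and fix $z$ modulo $e_2,\dots,e_r$. This is the group $\rho^{-1}(R_r)$, and the map $\chi$ for $\Bes_{r-1}$ restricts to $\chi'$ on it.

Define a functional on $\IndCoh(\LS_{\Gm})$ by
$$
\phi_d(F)=\RG(\LS_{\Gm},\Gtr F\langle-d\rangle).
$$
It factors through $\Psi$. For the parabolic $\check B\times\check Q$, base change and the projection formula give
\begin{equation}\label{eq_CT}
(\phi_d\otimes\id)\CT^s(\cL_{r-1})\simeq\cW_r(-d\epsilon_1).
\end{equation}

\Step2 By (L4), the functor $q_!p^*$ of Section~8.1 is right adjoint to the Eisenstein functor for the opposite parabolic, up to a shift depending only on $\deg L$. That parabolic is the stabilizer of $L^-$, and $\deg L^-=-\deg L+\on{const}$. By (L4) and Lemma~\ref{Lm_Psi}, $q_!p^*\Theta'$ corresponds to $\Psi\CT^s(\cL_{r-1})$, up to such shifts and a translation along $\Pic X$. The weight $d$ corresponds to the component $\deg L=d+\on{const}$.

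The functional $\phi_d$ vanishes in all weights other than $d$. The constant sheaf on the corresponding component of $\Pic X$ goes under $\LL_{\Gm}$ to a shift of the skyscraper of weight $d$ at the trivial local system. The value of $\phi_d$ on this skyscraper is one-dimensional. So (\ref{eq_CT}) and Lemma~\ref{Lm_asympt} show that for $U$ open of finite type and $d\gg0$,
\begin{equation}\label{eq_U}
\big(\LL^{-1}\Psi\cW_r(-d\epsilon_1)\big)|_U\approx\Theta|_U.
\end{equation}

\Step3 Apply $\LL^{-1}\Psi$ to the triangle of Proposition~\ref{Pp_unfold}. By Lemma~\ref{Lm_Psi} and (L4), $\LL^{-1}\Psi(\cK_d)$ is a colimit of Eisenstein series. They come from the components where $E_B$ has an isotropic line subbundle of degree $\ge d-\on{const}$. For $d\gg0$ no point of $U$ admits such a subbundle, so $\LL^{-1}\Psi(\cK_d)$ vanishes on $U$. Together with (\ref{eq_U}), this gives
$$
(\LL^{-1}\Psi\cL_r)|_U\approx\Theta|_U.
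$$
The shift is independent of the nonempty open substack $U$, because $\Theta|_U$ is bounded and nonzero. By Lemma~\ref{Lm_glue}, $\LL^{-1}\Psi\cL_r\approx\Theta$. \qed

\Par{8.3} \emph{Proof of Theorems~\ref{Th1} and \ref{Th3}.} Recall that $\cL_r$ is invariant under the Chevalley involutions. By (L5) and Theorem~\ref{Th4}, the functors $F_B$ and $F_A$ correspond, up to a shift, to the functors defined by the kernel $\Psi\cL_r$ through Serre duality.

On the full categories $\IndCoh$, the kernel $\cL_r=\pi_*\cE_r$ defines the functors $F\mapsto\pi_{B*}(\cE_r\otimes^!\pi_A^!F)$ and $F\mapsto\pi_{A*}(\cE_r\otimes^!\pi_B^!F)$. The dual of $\Psi$ is the inclusion of $\IndCoh_{\Nilp}$. So applying $\Psi$ to the kernel restricts these functors to $\IndCoh_{\Nilp}$ and composes them with $\Psi$. This is Theorem~\ref{Th3}. For $r=0$ we have $\Bes_0=\check A$ and $\cE_0=\omega$, which gives Theorem~\ref{Th1}. \qed

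\end{document}
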